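# Positive energy in anti-de Sitter space without spinors, and the spacetime Horowitz–Myers conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For negative cosmological constant, we show that initial data satisfying the dominant energy condition can be replaced by time-symmetric vacuum data on the same manifold without increasing the energy. There is no restriction on the dimension, the interior topology or the mean curvature. We deduce the anti-de Sitter positive energy theorem in all dimensions without a spin assumption, with momentum and angular momentum bounds and with rigidity. We also extend the Brendle–Hung solution of the Horowitz–Myers conjecture from Riemannian metrics to general initial data.

## 1. Introduction

### Previous results

Eichmair, Huang, Lee and Schoen [EHLS] removed the spin assumption from the spacetime positive mass theorem $E\ge|P|$ in dimensions $n\le7$. After the Riemannian work of Brendle and Wang [BW1], the asymptotically flat and hyperboloidal theorems are now known in all dimensions [BW2, HKLZ, T]. These results concern zero cosmological constant. For negative cosmological constant, two basic problems have remained open.

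1. **Anti-de Sitter (AdS) positive energy.** Spinors give the theorem on spin manifolds [Ma, CMT, HZ]. Without spin, the Riemannian theorem covers maximal data, those with $\operatorname{tr}k=0$. The general theorem is described in [HKLZ] as "so far completely unknown in the non-spin setting".

2. **The Horowitz–Myers conjecture** [HM]. It says that the AdS soliton has least energy among solutions of Einstein's equations with its asymptotics. This energy is negative, and Witten's argument does not apply. Brendle and Hung [BH1, BH2] proved the Riemannian case for $n\le7$ under a topological hypothesis. They assume $R_g\ge-n(n-1)$, which the dominant energy condition does not imply for non-maximal data.

Cha–Khuri [CK] and Meco [Me] proposed reductions of AdS data to time symmetry, conditional on solving coupled systems. For $n=3$ and spherical infinity, a Penrose inequality for non-maximal data with timelike mass vector appears in [O2].

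### Setting

Let $n\ge3$. Let $(\Sigma^{n-1},\gamma)$ be closed and connected, with $\mathrm{Ric}_\gamma=\kappa(n-2)\gamma$ and $\kappa\in\{0,\pm1\}$. The model metric and its potential are
$$b=\frac{dr^2}{r^2+\kappa}+r^2\gamma,\qquad V=\sqrt{r^2+\kappa}.$$
A tensor is $O(r^{-s})$ if it and each of its covariant derivatives have $b$-norm at most a constant times $r^{-s}$.

A *data set* $(M^n,g,k)$ is smooth, connected and without boundary, and the complement of a compact set is identified with $(r_0,\infty)\times\Sigma$. We require $g-b$ and $k$ to be $O(r^{-q})$ for some $q>n/2$. Decreasing $q$, we assume $q<n-1$. Put
$$2\mu=R_g+n(n-1)+(\operatorname{tr}k)^2-|k|^2,\qquad \pi=k-(\operatorname{tr}k)g,\qquad J=\operatorname{div}\pi .$$
We always assume $r\mu\in L^1$ and the **dominant energy condition** $\mu\ge|J|$.

Suppose $\nabla_b^2N_0=N_0b$ and $Y_0$ is a Killing field of $b$, both $O(r)$. With $e=g-b$, the usual Hamiltonian charge is, up to normalization,
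$$H(N_0,Y_0)=\lim_{R\to\infty}\int_{r=R}\Big(N_0(\operatorname{div}e-d\operatorname{tr}e)+(\operatorname{tr}e)\,dN_0-e(\nabla N_0,\cdot)-2\pi(Y_0,\cdot)\Big)(\nu),$$
computed with $b$. The divergence of this one-form is $N_0\,DR_b(e)-2(\operatorname{div}_b\pi)(Y_0)$, which is integrable. The *energy* is $E=H(V,0)$.

We call the following pairs $(N_0,Y_0)$ *static frames*.

- **(A)** For any $\gamma$, the pair $(V,0)$.
- **(T)** For a flat torus, the pair $\big(r\sqrt{1+|\omega_0|_\gamma^2},\,\omega_0^{\sharp}\big)$. Here $\omega_0$ is a parallel one-form on $\Sigma$ that extends to a closed form on $M$, and $\sharp$ is taken with $\gamma$.
- **(S)** For the round sphere, use $x\in\mathbb R^n$ with $|x|=r$. For orthogonal $a,a'\in\mathbb R^n$ of norm less than $1$, take $\big((1-|a|^2)(1-|a'|^2)\big)^{-1/2}$ times
$$\big(V+a\cdot x,\ \ Va'+(a\cdot x)a'-(a'\cdot x)a\big).$$

Set $u_0^2=N_0^2-|Y_0|_b^2$ and $\omega_0=u_0^{-2}b(Y_0,\cdot)$. In each case:

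- $N_0/r$ and $u_0/r$ are smooth and positive up to $1/r=0$.
- $\omega_0=O(r^{-1})$, $\omega_0(r\partial_r)=O(r^{-2})$, and $\omega_0$ extends to a closed form on $M$.
- In a suitable chart, $\bar b=b+u_0^2\omega_0^2$ is a model metric with potential $u_0$. Its cross-section is $\gamma$ in (A) and (S), and $\gamma+\omega_0^2$ in (T).

To check (S), view AdS as the quadric in $\mathbb R^{n,2}$, with timelike basis vectors $e_0,e_0'$ and slice $x+Ve_0$. The rotation of the timelike plane spanned by $e_0-a$ and $e_0'-a'$ is conjugate to the standard time translation. Along the slice its generator is $N_0e_0'-Y_0$. The slice is a graph over a static hyperbolic slice of this generator, with height $f_0=\arctan\big(\mathrm{const}\cdot(a'\cdot x)/(V+a\cdot x)\big)$, and $\omega_0=df_0$.

### New results

**Theorem 1 (reduction to time symmetry).** *For every data set and static frame there is a metric $\hat g$ on $M$ with*
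$$R_{\hat g}=-n(n-1),\qquad \hat g-\bar b=O(r^{-q}),\tag{1}$$
*such that one of the following holds.*

1. $E(\hat g)<H(N_0,Y_0)$.
2. $E(\hat g)=H(N_0,Y_0)$, *and $(M,g,k)$ is the slice $T=0$ of $-u^2(dT+\omega_0+df)^2+\hat g$. Here $u>0$, $\Delta_{\hat g}u=nu$, and both $u/u_0-1$ and $rf$ are $O(r^{-q})$.*

*If in case 2 the metric $\hat g$ minimizes $E$ subject to (1), then $\nabla^2_{\hat g}u=u(\mathrm{Ric}_{\hat g}+n\hat g)$. That is, the spacetime is vacuum.*

For spherical infinity, define the centre of mass, momentum and angular momentum by
$$\mathcal C\cdot a=H(a\cdot x,0),\quad \mathcal P\cdot a'=H(0,Va'),\quad \mathcal J(a,a')=H\big(0,(a\cdot x)a'-(a'\cdot x)a\big).$$

**Theorem 2 (AdS positive energy without spin).** *Let $n\ge3$ and let $\Sigma$ be the round sphere. For all orthogonal $a,a'$ with $|a|,|a'|\le1$,*
$$E+\mathcal C\cdot a+\mathcal P\cdot a'+\mathcal J(a,a')\ge0 .$$
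*In particular $E\ge|\mathcal C|$, $E\ge|\mathcal P|$ and $E\ge|\mathcal J(a,a')|$. If equality holds for some $|a|,|a'|<1$, for instance if $E=0$, then $(M,g,k)$ is a spacelike slice of AdS.*

Now let $\Sigma=S^1\times T^{n-2}$ with any flat metric. Let $\ell$ be the length of a closed geodesic homotopic to the $S^1$ factor. The AdS soliton that contracts this circle has energy
$$E_{\rm sol}=-\operatorname{vol}(\gamma)\Big(\frac{4\pi}{n\ell}\Big)^n .$$
Let $|P|$ be the maximum of $H(0,\omega^\sharp)$ over unit parallel forms $\omega$ with zero period on $S^1$.

**Theorem 3 (spacetime Horowitz–Myers inequality).** *Let $3\le n\le7$. Suppose $M$ is orientable and the projection of the end to $T^{n-2}$ extends to $M$. Then*
$$E\ge E_{\rm sol}+|P| .$$
*Suppose also that $\gamma$ is a rectangular product and $g=b+r^{2-n}Q+O(r^{-n-\delta})$, with $\delta>0$ and $Q$ a smooth tensor on $\Sigma$. If $E=E_{\rm sol}$, then $(M,g,k)$ is a spacelike slice of a spacetime locally isometric to the AdS soliton.*

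**Scope.** Theorem 1 uses only classical elliptic theory. Theorems 2 and 3 also use the Riemannian theorems quoted in Section 5, and the restrictions in Theorem 3 are those of Brendle and Hung. For $n\ge4$, spinors give stronger bounds involving several rotation planes at once, such as $E\ge|\mathcal J_{12}|+|\mathcal J_{34}|$. I do not prove those without spin. I also do not treat equality when $|a|=1$ or $|a'|=1$.

**Method.** We solve the system
$$\operatorname{div}\big(\nabla N-k(Y)\big)=nN,\qquad \operatorname{div}Y=N\operatorname{tr}k,\qquad Y=(N^2-|Y|^2)(\omega_0+df)$$
for a lapse $N$ and a height $f$, after adding a small capillarity term. Since $|Y|<N$, the lapse solves a linear equation with bounded drift, however steep the graph is. The conformal change is made afterwards and is controlled by Green's identity. If the graph blows up, we gain a definite amount of energy.

The warped graph metric, a form of identity (4), and the idea of coupling the warping factor to the graph are due to Bray and Khuri [BK]. I also recall such a coupling, combined with a conformal factor, from recent work on the Penrose inequality [O1]. The capillarity term is due to Schoen and Yau [SY] and is also used in [BW2]. The gradient estimate adapts Korevaar's method [Ko].

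## 2. Identities

Extend $r\ge1$, $N_0>0$ and the closed form $\omega_0$ smoothly to $M$. Unmarked operations use $g$. Let
$$\Phi(p)=\frac{2p}{1+\sqrt{1+4|p|^2}},$$
the inverse of the map $v\mapsto v/(1-|v|^2)$ on the unit ball. Given functions $N>0$ and $f$, put
$$\omega=\omega_0+df,\qquad v=\Phi(N\omega),\qquad Y=Nv,\qquad u=N\sqrt{1-|v|^2},$$
$$U=\log u,\qquad \bar g=g+u^2\omega^2,\qquad h=N^{-1}\operatorname{sym}\nabla Y .$$
Then $Y=u^2\omega$, $\bar g^{-1}=g^{-1}-v\otimes v$, and $u\,d\mathrm{vol}_{\bar g}=N\,d\mathrm{vol}_g$. From $d\omega=0$ and $N^2=u^2+|Y|^2$ we get
$$\nabla_iY_j=Nh_{ij}+U_iY_j-U_jY_i,\qquad \nabla\log N=h(v)+\bar\nabla U.\tag{2}$$

Given also a function $\phi>0$, define
$$\hat g=\phi^{\frac2{n-1}}\bar g,\qquad W=\log(u/\phi),\qquad Z=N\phi\,\bar\nabla W,$$
$$A=h-k,\qquad X=\nabla N-k(Y)-(\operatorname{tr}A)Y,\qquad S=R_{\bar g}-\frac{2\bar\Delta u}u+n(n+1),$$
and
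$$\Gamma(\phi)=\tfrac n2\Big((n+1)\phi-(n-1)\phi^{\frac{n+1}{n-1}}\Big).\tag{3}$$
The function $\Gamma$ is strictly concave, with maximum $\Gamma(1)=n$.

**Lemma 4.** *For arbitrary $g,k,N,f,\phi$,*
$$\frac2N\operatorname{div}X=2n-S+2(\mu-J(v))+|A|^2-(\operatorname{tr}A)^2,\tag{4}$$
$$\frac2N\operatorname{div}Z=2\Gamma(\phi)-\phi S-\frac n{n-1}\frac{|d\phi|_{\bar g}^2}{\phi}+\phi^{\frac{n+1}{n-1}}\big(R_{\hat g}+n(n-1)\big).\tag{5}$$

*Proof.* Write one Lorentzian metric in two ways:
$$-u^2(dT+\omega)^2+\bar g=-N^2dT^2+g(dx-YdT,\,dx-YdT).\tag{6}$$
The slices $T=\mathrm{const}$ have metric $g$, unit normal $(\partial_T+Y)/N$ and second fundamental form $h$. Compute the scalar curvature by the warped product formula on the left and by the lapse–shift formula on the right:
$$S-n(n+1)=R_g+|h|^2+(\operatorname{tr}h)^2+2v\cdot\nabla\operatorname{tr}h-2\Delta N/N.$$
Also
$$N^{-1}\operatorname{div}X=\Delta N/N-(\operatorname{div}k)(v)-\langle k,h\rangle-v\cdot\nabla\operatorname{tr}A-\operatorname{tr}A\operatorname{tr}h .$$
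Adding twice this equation to the previous one gives (4).

The relation between the volume forms gives $\operatorname{div}Z=\frac Nu(\phi\bar\Delta u-u\bar\Delta\phi)$. Now (5) follows from the conformal formula
$$\phi^{\frac2{n-1}}R_{\hat g}=R_{\bar g}-\frac{2\bar\Delta\phi}{\phi}+\frac n{n-1}|d\log\phi|_{\bar g}^2.\qquad\square$$

**Lemma 5.** *Suppose $N/N_0-1$, $rf$ and $\phi-1$ are $O(r^{-q})$, and $R_{\hat g}=-n(n-1)$. Then*
$$E(\hat g)-H(N_0,Y_0)=2\lim_{R\to\infty}\int_{r=R}(Z-X)\cdot\nu .$$

*Proof.* Consider the background $(g,k,N,f,\phi)=(b,0,N_0,0,1)$ on the end. There $\mu$, $J$, $A$, $S$ and $R_{\hat g}+n(n-1)$ vanish, and $Z=X$ by (2). Subtract (4) from (5) and linearize at the background, denoting linearizations by dots. Since $\Gamma'(1)=0$, every perturbation satisfies
$$2\operatorname{div}_b(\dot Z-\dot X)\,d\mathrm{vol}_b=u_0\,DR_{\bar b}(\dot{\hat g})\,d\mathrm{vol}_{\bar b}-\big(N_0\,DR_b(\dot g)-2\dot J(Y_0)\big)\,d\mathrm{vol}_b .$$
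The two terms on the right are the divergences of the charge integrands for $E$ and $H$. Hence
$$2\,\mathrm{flux}(\dot Z-\dot X)-(E\text{-flux})+(H\text{-flux})$$
is the same on all cross-sections. We can cut off the perturbation near an inner cross-section without changing it near a given outer one, so this quantity is zero.

The nonlinear remainders are $O(r^{1-2q})$. Their flux is $O(R^{n-2q})$, which tends to zero. $\square$

## 3. Solving the system

For $0<\varepsilon\le1$ and a smooth compactly supported $\varpi:M\to[0,1]$, consider
$$\operatorname{div}(\nabla N-k(Y))=nN,\qquad \operatorname{div}Y=N(\operatorname{tr}k+\tau),\qquad \tau=\varepsilon\varpi f.\tag{7}$$

**Proposition 6.** *One can choose $\varpi$, with support $K$, so that for every $\varepsilon$ the system (7) has a smooth solution with $N/N_0-1$ and $rf$ in $O(r^{-q})$. Put $L=1+\sup|f|$. With constants independent of $\varepsilon$:*

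- **(a)** *$C^{-1}r\le N\le Cr$, and $|f|\le C$ outside $K$. The decay bounds are uniform on a fixed region $\{r\ge R_2\}$ disjoint from $K$. On all of $M$ they depend only on an upper bound for $L$.*
- **(b)** *$\varepsilon L\le C$ and $v\cdot d\tau\ge-C\varepsilon$.*
- **(c)** *$u\ge(CL)^{-1}$ and $\int_Ku^{-1}\le C\sqrt L$.*
- **(d)** *If $L>4$, then $\operatorname{vol}\{|f|>L/2\}\ge C^{-1}$.*

The manifold has bounded geometry. Let $B_x$ denote geodesic balls of a fixed small radius, on which $r$ varies by a factor of at most $2$. Let $C^j_s$ be the space with norm $\sup_x r(x)^s\|\cdot\|_{C^{j,1/2}(B_x)}$. Fix $p=2n$.

### 3.1. Linear theory

We use the following standard fact.

**(L)** *Let $\mathcal A$ be uniformly elliptic, with bounded $C^{0,1/2}$ coefficients and nonpositive zeroth-order term. Suppose $s>0$ and $\mathcal Ar^{-s}\le-cr^{-s}$ outside a compact set. Then $\mathcal A:C^2_s\to C^0_s$ is invertible, with a bound depending only on these data.*

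To see this, solve Dirichlet problems on an exhaustion. The barrier bounds the solutions in terms of the source and their supremum on a compact set. If that supremum were unbounded, a rescaled limit would be a nonzero decaying solution of a homogeneous equation. This contradicts the strong maximum principle.

Since $(\Delta-n)r^{-s}=\big((s+1)(s-n)+o(1)\big)r^{-s}$, (L) applies to $\Delta-n$ for $0<s<n$. So there is a positive $N_*=N_0+O(r^{1-q})$ with $\Delta N_*=nN_*$.

For the same $s$, the operator $\mathcal G=(\Delta-n)^{-1}\operatorname{div}$ sends measurable fields bounded by $r^{-s}$ to functions with $W^{1,p}(B_x)$ norm at most $Cr(x)^{-s}$. Indeed, split the field by a partition of unity, solve on balls, cut off, and remove the smooth error by (L).

**Lemma 7.** *Let $\beta$ be a measurable vector field with $|\beta|\le|k|$. The equation $\operatorname{div}(\nabla N-N\beta)=nN$ has a unique solution with $r^{q-1}(N-N_*)$ bounded. Uniformly in $\beta$,*
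$$\|N-N_*\|_{W^{1,p}(B_x)}\le Cr(x)^{1-q},\qquad C^{-1}r\le N\le Cr .$$

*Proof.* With $y=N-N_*$, the equation is $y-\mathcal G(y\beta)=\mathcal G(N_*\beta)$. Work with continuous functions and the norm $\sup r^{q-1}|y|$. Then $\mathcal G(y\beta)$ decays in $W^{1,p}$ at any rate $s$ with $n-1<s<\min(n,2q-1)$. So $y\mapsto\mathcal G(y\beta)$ is compact, uniformly in $\beta$.

If $y=\mathcal G(y\beta)$, then $y$ and $\nabla y$ lie in $L^1\cap L^2$. Test with $y_\eta=\max(-1,\min(y/\eta,1))$ to get
$$n\int yy_\eta\le C\int_{0<|y|<\eta}|\nabla y| .$$
Letting $\eta\to0$ gives $y=0$. The Fredholm alternative now gives existence and uniqueness.

If the bounds were not uniform, rescaling and taking a weak-* limit of the fields $\beta$ would produce a nonzero homogeneous solution. Finally, $\min(N,0)$ has compact support, so the same test shows $N\ge0$. Harnack's inequality [GT, Theorem 8.20] carries the lower bound inward from infinity. $\square$

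### 3.2. A priori estimates

Put $\Theta(N)=N^{-1}\operatorname{div}(N\Phi(N\omega_0))$. For $\lambda\in[0,1]$ put
$$\theta_\lambda=\lambda\operatorname{tr}k+(1-\lambda)\Theta(N_*).$$
This is $O(r^{-q})$, because $Y_0$ is Killing for $b$. We estimate smooth solutions of
$$\operatorname{div}(\nabla N-\lambda k(Y))=nN,\qquad \operatorname{div}Y=N(\theta_\lambda+\tau)\tag{8}$$
with $N/N_0-1\in C^1_q$ and $f\in C^2_{1+q}$. Lemma 7 applies with $\beta=\lambda k(v)$. Constants are independent of $\lambda$ and $\varepsilon$, and in Steps 1 and 2 also of $\varpi$.

To *rescale on $B_x$* means to divide $N,u,Y$ by $r(x)$ and multiply $f,\omega,\omega_0$ by $r(x)$. This leaves $v$ and $h$ unchanged. It makes $N$ comparable to $1$ and $\omega_0$ bounded.

**Step 1: a De Giorgi lemma.** *There is $c_1>0$ such that, for all $x$ and all $m\ge0$,*
$$\operatorname{vol}\big(B_x\cap\{r(x)f>m\}\big)\le c_1\quad\Longrightarrow\quad r(x)f(x)\le m+1.\tag{9}$$
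*The same holds for $-f$.*

Rescale on $B_x$. Then $Y\cdot df\ge c|df|-C$, and $\operatorname{div}Y\ge-C$ where $f>0$. Let $B_j$ be the concentric ball with $(1+2^{-j})/2$ times the radius, and put
$$m_j=m+1-2^{-j},\quad w_j=\min\big((f-m_j)_+,2^{-j-1}\big),\quad y_j=\operatorname{vol}(B_j\cap\{f>m_j\}).$$
Choose a cutoff $\eta_j$ supported in $B_j$, equal to $1$ on $B_{j+1}$, with $|d\eta_j|\le C2^j$. Testing the second equation with $\eta_jw_j$ gives $\int|d(\eta_jw_j)|\le Cy_j$. By the Sobolev inequality,
$$y_{j+1}\le C(2^jy_j)^{n/(n-1)} .$$
Thus $y_j\to0$ if $y_0$ is small, which proves (9).

**Step 2: the height near infinity.** Put
$$\Psi(s)=\sqrt{1+s^2}-1,\quad f_1=\max(-1,\min(f,1)),\quad F=rf_1,\quad D=r|df_1| .$$
We claim that, for some fixed $\vartheta\in(0,1)$,
$$\int_M r^\vartheta\Psi(F)\le C.\tag{10}$$

For large $r$,
$$\operatorname{div}\big(r^\vartheta\Psi(F)\nabla\log r\big)\ge r^\vartheta\big(\Psi(F)-2\min(1,|F|)D\big)\ge r^\vartheta\big(\tfrac12\Psi(F)-C\Psi(D)\big).$$
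Integrate over $\{r\ge2R\}$, with $R$ large. The inner boundary term has a favourable sign, and the term at infinity vanishes. With $C$ independent of $R$ and $\vartheta$, we get
$$\int_{r\ge2R}r^\vartheta\Psi(F)\le C\int_{r\ge2R}r^\vartheta\Psi(D).\tag{11}$$

Let $Y_1=N\Phi(N\omega_0)$ and $Y_*=N_*\Phi(N_*\omega_0)$. By Lemma 7,
$$|Y_1-Y_*|+|\operatorname{div}(Y-Y_*)-N\tau|\le Cr^{1-q}.$$
The derivative $\Phi'$ is positive definite and $N\omega_0$ is bounded. Integrating $\Phi'$ along a segment gives
$$(Y-Y_1)\cdot df_1\ge c\Psi(D).$$
Also
$$|f_1||Y-Y_1|\le C|F|\min(1,r|df|)\le C\big(\Psi(F)+\Psi(D)\big),$$
where on $\{|f|\ge1\}$ we use $|F|\ge1$.

Test $\operatorname{div}(Y-Y_*)$ with $\zeta r^\vartheta f_1$, where $\zeta=0$ for $r\le R$ and $\zeta=1$ for $r\ge2R$. Since $\tau f_1\ge0$,
$$c\int\zeta r^\vartheta\Psi(D)\le C_R+C\int\zeta r^\vartheta\Big(\vartheta\Psi(F)+\vartheta\Psi(D)+r^{-q}(|F|+D)\Big).$$
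When $r^{-q}\le\vartheta$ we have $r^{-q}s\le\vartheta\Psi(s)+\vartheta^{-1}r^{-2q}$. Moreover $r^{\vartheta-2q}$ is integrable. Choose $\vartheta$ small and then $R$ large, and absorb terms using (11). This proves (10).

By (9) and (10), there is $R_1$ such that
$$r|f|\le2\quad\text{on }\{r\ge R_1\}.\tag{12}$$
**Now fix $\varpi$ equal to $1$ on $\{r\le2R_1\}$.**

**Step 3: the height in the interior.** Let $\zeta$ now be a compactly supported cutoff equal to $1$ on $K$. On its support, $Y\cdot df\ge c|df|-C$.

Testing the second equation of (8) with $\zeta f_1$ gives $\int|\tau|\le C$. Chebyshev's inequality, (9) and (12) then give $\varepsilon L\le C$. In particular $|\operatorname{tr}h|\le C$.

Since $v\cdot\omega\ge0$ and $f$ is bounded on the support of $d\varpi$, we have $v\cdot d\tau\ge-C\varepsilon$. This proves (b). Statement (d) is (9) applied at a maximum point of $|f|$.

Testing with $\zeta f$ gives $\int_K|df|\le CL$. We have
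$$u^{-2}=N^{-2}+|v|^2u^{-2}=N^{-2}+N^{-1}v\cdot\omega.\tag{13}$$
So $\int_Ku^{-2}\le CL$, which gives the integral bound in (c).

**Step 4: the gradient.** We prove
$$\frac{r(x)}{u(x)}\le C\Big(1+\sup_{B_x}r|f|\Big).\tag{14}$$
Together with (12), this completes (c).

Define
$$G=(1+|v|^2)I-2v\otimes v,\qquad \mathcal Lw=N^{-2}\operatorname{div}(N^2G\nabla w).$$
Write $|dU|_G^2=G(dU,dU)$. This equals $|dU|^2_{\bar g}+|dU\wedge v|^2$, where $|dU\wedge v|^2=|v|^2|dU|^2-(v\cdot dU)^2$.

From (2) we obtain $N^2G\nabla U=N\nabla N-\nabla_YY$. Take the divergence and use
$$\operatorname{div}\nabla_YY=\nabla_iY^j\nabla_jY^i+Y\cdot\nabla\operatorname{div}Y+\mathrm{Ric}(Y,Y).$$
The result is
$$\mathcal LU=\frac{\Delta N}N+|\nabla\log N|^2-|h|^2+2|dU\wedge v|^2-v\cdot\nabla\operatorname{tr}h-(\operatorname{tr}h)\,v\cdot\nabla\log N-\mathrm{Ric}(v,v).$$

We bound the terms as follows.

- The first equation of (8) gives $|\Delta N|/N\le C(1+|h|)$.
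- Step 3 gives $v\cdot\nabla\operatorname{tr}h\ge-C$.
- Since $\operatorname{tr}h$ is bounded, $|h(v)|\le\sqrt{(n-1)/n}\,|h|+C$. So (2) gives $|\nabla\log N|\le\sqrt{(n-1)/n}\,|h|+|dU|_G+C$.

Therefore
$$\mathcal LU\le-c|h|^2+C(1+|dU|_G^2).\tag{15}$$
By (2) we also have $|\nabla v|+|\nabla\log N|\le C(|h|+|dU|_G)$.

Rescale on $B_x$. Write $\omega=dw$ there, with $|w|\le\Lambda:=C(1+\sup_{B_x}|f|)$. Since $N^2G\omega=Y$,
$$\mathcal Lw=\frac{\operatorname{tr}h}N,\qquad |dw|_G^2=\frac{|v|^2}{u^2}.$$
Let $\eta$ be a cutoff in $B_x$ with $\eta(x)=1$, and let $\delta>0$ be small. Consider a maximum point of
$$\log\eta-U+\delta w^2/\Lambda^2 .$$
The first derivative vanishes there, so $|dU|_G^2\le C\delta^2\Lambda^{-2}|v|^2u^{-2}+C\eta^{-2}$. Also
$$\mathcal L\log\eta\ge-C\eta^{-2}-C\eta^{-1}(|h|+|dU|_G).$$
Applying $\mathcal L$ at the maximum and using (15) gives
$$0\ge(2\delta-C\delta^2)\Lambda^{-2}|v|^2u^{-2}-C\eta^{-2}.$$
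Fix $\delta$ small. By (13), $\eta/u\le C\Lambda$ at the maximum point, and hence everywhere. This proves (14).

**Step 5: regularity and decay.** On a rescaled ball where $u\ge c$, the form $\omega$ is bounded and the second equation of (8) is uniformly elliptic. Differentiate it in coordinates. Since $N\in W^{1,p}$, each $\partial_if$ solves a linear equation in divergence form whose source is the divergence of an $L^p$ field. By [GT, Theorem 8.24], $df$ is Hölder continuous.

Schauder estimates, applied alternately to the two equations, then bound all derivatives. By (12) and (14), these bounds are uniform near infinity and depend only on $L$ elsewhere. Lemma 7 now gives $N/N_0-1=O(r^{-q})$. By (10) and interpolation, $rf\to0$ in $C^1(B_x)$ as $x\to\infty$, uniformly over all solutions.

Expand
$$N^{-1}\operatorname{div}Y=N\langle\Phi'(N\omega),\nabla^2f\rangle+B_N(x,df),$$
where $B_N(x,\xi)$ involves $N$ and $\nabla N$, and $B_N(x,0)=\Theta(N)$. Define the linear operator
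$$\mathcal A_{N,f}\,y=N\langle\Phi'(N\omega),\nabla^2y\rangle+\Big(\int_0^1\partial_\xi B_N(x,t\,df)\,dt\Big)\cdot dy .$$
The second equation of (8) becomes
$$(\mathcal A_{N,f}-\varepsilon\varpi)f=\theta_\lambda-\Theta(N).\tag{16}$$

At infinity, the coefficients of $r^{-1}\mathcal A_{N,f}$ approach those of $r^{-1}\mathcal A_0$, where $\mathcal A_0$ is the linearization at the background:
$$\mathcal A_0y=N_0^{-1}\operatorname{div}_b\Big(u_0^2\Big(I-\frac{2v_0\otimes v_0}{1+|v_0|^2}\Big)\nabla y\Big),\qquad v_0=Y_0/N_0.$$
Since $v_0\cdot\nabla\log r=O(r^{-1})$,
$$\mathcal A_0r^{-s}=\frac{u_0^2}{N_0}\big(s(s-n-1)+o(1)\big)r^{-s}.$$
So $\mathcal A_{N,f}\,r^{-1-q}\le-cr^{-q}$ on a fixed region $\{r\ge R_2\}$. The right side of (16) is $O(r^{-q})$. The maximum principle and Schauder estimates give $f=O(r^{-1-q})$, which proves (a).

### 3.3. Existence

Fix $\varepsilon$ and $0<q'<q$. Let $\mathcal B=C^0_{q'}\times C^1_{1+q'}$. Given $(z,f)\in\mathcal B$ and $\lambda\in[0,1]$, let $\tilde N$ be the solution from Lemma 7 with
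$$\beta=\lambda k\big(\Phi(N_*e^z(\omega_0+df))\big).$$
Schauder estimates give $\tilde z=\log(\tilde N/N_*)\in C^1_q$. Next solve
$$(\mathcal A_{\tilde N,f}-\varepsilon\varpi)\tilde f=\theta_\lambda-\Theta(\tilde N),\qquad \tilde f\in C^2_{1+q}.$$
This is possible by (L), after dividing by $r$, with the barrier of Step 5. The bounds are uniform on bounded subsets of $\mathcal B$.

The map $(\lambda,z,f)\mapsto(\tilde z,\tilde f)$ gains both regularity and decay, so it is compact. It is continuous by uniqueness for the two linear problems. It vanishes at $\lambda=0$.

Its fixed points are smooth solutions of (8). They are bounded in $\mathcal B$ by Step 5 and $L\le C/\varepsilon$. The Leray–Schauder theorem [GT, Theorem 11.6] gives a fixed point at $\lambda=1$. This proves Proposition 6. $\square$

## 4. Proof of Theorem 1

### 4.1. The conformal factor

We recall the solution of the Yamabe problem in this setting (compare [ACF]). Let $\bar g$ differ from a model metric by $O(r^{-q})$. We seek $\psi>0$ with
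$$-\tfrac{4(n-1)}{n-2}\bar\Delta\psi+R_{\bar g}\psi+n(n-1)\psi^{\frac{n+2}{n-2}}=0.\tag{17}$$
Let $y=(R/r)^q$, using the radial coordinate of that model. Since $q<n-1$, for large $R$ we have on $\{r\ge R\}$
$$-\bar\Delta y\ge cy,\qquad |R_{\bar g}+n(n-1)|\le CR^{-q}y .$$
Hence $(1-y)_+$ is a subsolution, and $1+C'\min(1,y)$ is a supersolution for large $C'$. There is a solution $\psi=1+O(r^{-q})$ between them. It is positive by the strong maximum principle.

There is also a local upper bound for $\psi$ that depends only on the local geometry of $\bar g$. It follows by evaluating (17) at a maximum of $\eta\psi^{2/(n-2)}$, where $\eta$ is a cutoff.

Apply this to the metric $\bar g$ of a solution of (7), and set $\phi=\psi^{2(n-1)/(n-2)}$. Then $\hat g$ satisfies (1). Since $\tau$ has compact support, Lemma 5 gives
$$E(\hat g)-H(N_0,Y_0)=2\int_M(\operatorname{div}Z-nN),\tag{18}$$
as a limit over the sets $\{r\le R\}$.

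We have $\operatorname{tr}A=\tau$ and $\operatorname{div}X=nN-\operatorname{div}(\tau Y)$. So (4) becomes
$$S=2(\mu-J(v))+|A|^2+\tau^2+2\tau\operatorname{tr}k+2v\cdot d\tau.\tag{19}$$
Here $\mu-J(v)\ge0$, by the dominant energy condition and $|v|<1$.

Take a sequence $\varepsilon\to0$ along which $L$ is either bounded or tends to infinity.

### 4.2. Bounded height

By (a), a subsequence of $(N,f)$ converges to a solution with $\tau=0$ and the same decay. Apply Section 4.1 to this limit. Equations (5), (18) and (19) give
$$H(N_0,Y_0)-E(\hat g)=\int_MN\Big(2\big(n-\Gamma(\phi)\big)+2\phi(\mu-J(v))+\phi|A|^2+\frac n{n-1}\frac{|d\phi|^2_{\bar g}}{\phi}\Big)\ge0 .$$
If equality holds, then $\phi=1$, $h=k$ and $S=0$. Thus $\hat g=\bar g$ and $\bar\Delta u=nu$, and (6) gives case 2.

### 4.3. Unbounded height

We show that case 1 holds once $L$ is large.

By (19) and (b), $S\ge-2s$, where $s=C(|\tau|+\varepsilon)\mathbf 1_K$ is uniformly bounded. By (3) and (5),
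$$\operatorname{div}Z\le N\big(\Gamma(\phi)+s\phi\big)\le N(n+Cs).\tag{20}$$

The function $W$ tends to $+\infty$ at infinity. At its minimum $\operatorname{div}Z\ge0$, so (20) forces $\phi\le C$ there. By (c),
$$e^{-W}\le CL\quad\text{on }M.$$

Choose a compactly supported cutoff $\zeta$ equal to $1$ on $K$, with $d\zeta$ supported in $\{2R_2\le r\le3R_2\}$. On that region $\bar g$ is uniformly controlled by (a), so $\phi\le C$ there. Integrate $\operatorname{div}(\zeta^2e^{-W}Z)$ and use (20) and Cauchy–Schwarz:
$$\int\zeta^2e^{-W}N\phi\,|dW|_{\bar g}^2\le C\int e^{-W}N\big(\zeta^2+\phi|d\zeta|^2\big)\le CL.\tag{21}$$

Let $\delta=L^{-1/8}$ and $\chi=\chi_0(f/(\delta L))$. Here $\chi_0$ is a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For large $L$, $\chi=1$ outside $K$. So we may replace $Z$ by $\chi Z$ in (18):
$$\tfrac12\big(E(\hat g)-H(N_0,Y_0)\big)=\int\chi(\operatorname{div}Z-nN)-n\int(1-\chi)N+\int d\chi(Z).$$

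*First term.* On the support of $\chi$, (b) gives $|\tau|+\varepsilon\le C\delta$. By (20), this term is at most $C\delta$.

*Second term.* For large $L$, $\chi=0$ on $\{|f|>L/2\}$. By (d), this term is at most $-c$, with $c>0$ independent of $L$.

*Third term.* Since $|\omega|_{\bar g}\le1/u$, we have $|d\chi|_{\bar g}\le C/(\delta Lu)$. Use $\phi e^W=u$, (21) and (c):
$$\Big|\int d\chi(Z)\Big|\le\Big(\int_Ke^{-W}N\phi|dW|^2_{\bar g}\Big)^{1/2}\Big(\int_KNu|d\chi|_{\bar g}^2\Big)^{1/2}\le CL^{1/2}\cdot\frac{L^{1/4}}{\delta L}=CL^{-1/8}.$$

Hence $E(\hat g)-H(N_0,Y_0)\le-2c+CL^{-1/8}$, which is negative for large $L$.

### 4.4. Minimizers are vacuum

Suppose case 2 holds and $\hat g$ is a minimizer. Let $\sigma$ be a compactly supported symmetric tensor. Since $\Delta_{\hat g}-n$ is invertible, the implicit function theorem gives a curve $g_t$ of metrics satisfying (1) and conformal to $\hat g+t\sigma$.

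The tensor
$$\mathcal S=DR_{\hat g}^*u=\nabla_{\hat g}^2u-u(\mathrm{Ric}_{\hat g}+n\hat g)$$
is trace-free, because $\Delta_{\hat g}u=nu$. Integrate $u\,DR_{\hat g}(\dot g)=0$ by parts. The boundary integrand agrees with that of $\dot E$ up to $O(r^{1-2q})$. Therefore
$$0=\dot E=-\int\langle\dot g,\mathcal S\rangle=-\int\langle\sigma,\mathcal S\rangle .$$
Since $\sigma$ is arbitrary, $\mathcal S=0$. This proves Theorem 1. $\square$

## 5. Proofs of Theorems 2 and 3

We use three Riemannian theorems. In each, $\hat g$ is complete with one end and has $R_{\hat g}=-n(n-1)$.

**(R1)** ([HKLZ, Theorem 1.1] with $k=g$; see also [T], and [HJM] for equality.) *Let $n\ge3$, let $\Sigma$ be the round sphere, and let $\hat g-b=O(r^{-q})$ with $q>n/2$. Then $E(\hat g)\ge0$, with equality only for hyperbolic space.*

**(R2)** [BH1]. *Let $n$ and $M$ be as in Theorem 3, and let $\hat g=b+r^{2-n}Q+O(r^{-n-\delta})$ with $Q$ smooth. Then*
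$$\int_\Sigma n\operatorname{tr}_\gamma Q\ge-\operatorname{vol}(\gamma)\Big(\frac{4\pi}{n\,\mathrm{sys}(\gamma)}\Big)^n.\tag{22}$$
*Here $\mathrm{sys}(\gamma)$ is the least length of a loop whose projection to $S^1$ has nonzero degree.* The left side of (22) equals $E(\hat g)$.

**(R3)** [BH2]. *If moreover $\gamma$ is a rectangular product and equality holds in (22), then the universal cover of $(M,\hat g)$ is $\mathbb R^2\times\mathbb R^{n-2}$ with the metric*
$$g_{\rm HM}=\frac{d\Upsilon^2}{\Upsilon^2(1-\Upsilon^{-n})}+\frac4{n^2}\Upsilon^2(1-\Upsilon^{-n})\,d\xi^2+\Upsilon^2g_{\mathbb R^{n-2}}.$$
The AdS soliton is $-\Upsilon^2dT^2+g_{\rm HM}$.

### Proof of Theorem 2

For $|a|,|a'|<1$, apply Theorem 1 with frame (S) and then (R1). The general case follows by continuity. Averaging the inequalities for $(a,a')$ and $(-a,-a')$, and then changing the sign of $a$, gives $E\ge|\mathcal J(a,a')|$.

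Suppose equality holds with $|a|,|a'|<1$. Then case 2 of Theorem 1 holds, and $\hat g$ is hyperbolic and minimizing. So $\nabla^2u=u\hat g$. Since $u$ is positive and proper, it is a multiple of $\cosh d(o,\cdot)$ for some point $o$. The form $\omega$ is exact, so (6) is the AdS metric. $\square$

### Proof of Theorem 3

**Step 1: the bound (22) holds for $E(\hat g)$ whenever $\hat g-b=O(r^{-q})$.**

Cut off $\hat g-b$ between $r=j$ and $r=2j$ and solve (17). This gives metrics $g_j$ with scalar curvature $-n(n-1)$ that are conformal to $b$ near infinity. The barriers give $g_j-b=O(r^{-q})$ uniformly in $j$.

Any limit of the conformal factors solves (17) for $\hat g$, so it equals $1$ by the maximum principle. Hence $g_j\to\hat g$ locally smoothly. The divergence of the energy integrand is uniformly $O(r^{1-2q})$, so $E(g_j)\to E(\hat g)$.

Fix $j$ and write the conformal factor as $\psi=1+y$. Near infinity,
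$$(r\partial_r-1)(r\partial_r+n)y=-r^{-2}\Delta_\gamma y+y^2\varrho(y),$$
with $\varrho$ smooth. Translations of the torus preserve this equation.

All torus derivatives of $y$ are $O(r^{-q})$, by induction on their order. Indeed, each new derivative is $O(r^{1-q})$, so it tends to zero, and the barrier $r^{-q}$ applies to the differentiated equation.

Integrating the displayed equation in $r$ finitely many times now gives
$$g_j=\big(1+wr^{-n}+O(r^{-n-1})\big)b,\qquad w\in C^\infty(\Sigma).$$
Directly, $E(g_j)=(n^2-1)\int_\Sigma w$. In the coordinate $\tilde r=r\big(1-\frac{w}{2n}r^{-n}\big)$, the metric has the form in (R2), with $Q=\frac{n+1}nw\gamma$. Since $n\operatorname{tr}_\gamma Q=(n^2-1)w$, Step 1 follows.

**Step 2: the inequality.**

Let $\omega$ be a unit parallel form whose period vanishes only on multiples of the $S^1$ class. Such forms are dense among those defining $|P|$. The class of $\omega$ is pulled back from $T^{n-2}$, so $\omega$ extends to a closed form on $M$.

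Use frame (T) with $\omega_0=-t\omega$. The new cross-section $\gamma_t=\gamma+t^2\omega^2$ has volume $\sqrt{1+t^2}\operatorname{vol}(\gamma)$. Only finitely many homotopy classes have $\gamma$-length below $\ell$, and $\omega$ has nonzero period on each nontrivial one. So $\mathrm{sys}(\gamma_t)=\ell$ for large $t$.

Theorem 1 and Step 1 give
$$\sqrt{1+t^2}\,E-t\,H(0,\omega^\sharp)\ge\sqrt{1+t^2}\,E_{\rm sol}.$$
Divide by $t$, let $t\to\infty$, and take the supremum over $\omega$. This gives $E\ge E_{\rm sol}+|P|$.

**Step 3: equality.**

Suppose $E=E_{\rm sol}$, and use frame (A). Step 2 applies to time-symmetric data too. So case 2 of Theorem 1 holds, and $\hat g$ is a minimizer. We have
$$\hat g=g+u^2df^2=g+O(r^{-2q}),\qquad 2q>n.$$
Thus $\hat g$ has the expansion required by (R3), and it is covered by $g_{\rm HM}$.

It remains to identify $u$. The curvature of $g_{\rm HM}$ differs from constant curvature $-1$ by a tensor of norm $c\Upsilon^{-n}$, with $c>0$. So $\Upsilon$ descends to a proper function on $M$, and every Killing field preserves it.

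Both $u$ and $\Upsilon$ satisfy the static equation, so $\Upsilon^2\nabla(u/\Upsilon)$ is a Killing field of $\hat g$. It is therefore divergence-free and tangent to the level sets of $\Upsilon$. Integration by parts gives
$$\int_{\Upsilon\le t}\Upsilon^2|\nabla(u/\Upsilon)|^2=0\quad\text{for all }t.$$
Hence $u$ is a constant multiple of $\Upsilon$, and (6) is locally the AdS soliton. $\square$
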